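\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\H{\mathbb{H}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\HH{\mathcal{H}}
\def\E{\mathcal{E}}
\def\DD{\mathcal{D}}
\def\s{\mathfrak{s}}
\def\e{\mathrm{e}}
\def\d{\mathrm{d}}
\def\<{\langle} \def\>{\rangle}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theo}{\textsc{Theorem}}
\newtheorem{lem}[theo]{\textsc{Lemma}}
\newtheorem{propo}[theo]{\textsc{Proposition}}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Weak type $(1,1)$ of heat maximal operators on arbitrary manifolds: a characterization of the sets of times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-1.2cm}

{\bf Abstract.} We determine all sets $T\subseteq(0,+\infty)$ for which the maximal operator $\sup_{t\in T}|\e^{t\Delta}f|$ is of weak type $(1,1)$ on every complete Riemannian manifold. They are the sets whose splitting number, an order of lacunarity, is finite. The best constant valid on all manifolds is comparable to this number. In particular, the lacunary heat maximal operator is always of weak type $(1,1)$, with a universal constant. When the bottom of the spectrum is positive, as on $\H^n\times M$ with $M$ arbitrary, a local version of the condition is enough. The same condition is necessary and sufficient in two pointwise ergodic theorems which are known to fail in $L^1$. It characterizes the subsequences along which the even powers of all self-adjoint Markov operators, and the even spherical averages of all free group actions, converge almost everywhere for integrable functions.

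\section{Introduction and main results}

The Riesz transform and the heat maximal operator are the two basic test cases for endpoint estimates on Riemannian manifolds. We begin by fixing the notation. Let $M$ be a connected complete Riemannian manifold, possibly weighted in the sense of \cite{G09}. We write $\mu$ for its measure, $\Delta$ for its non-positive Laplace operator, and $\lambda_1(M)$ for the bottom of the spectrum of $-\Delta$. The notation $A\lesssim B$ means that $A\le CB$ with an absolute constant $C$, and subscripts indicate any dependence on parameters. We write $A\sim B$ when both $A\lesssim B$ and $B\lesssim A$. For a non-empty set of times $T\subseteq(0,+\infty)$, put
$$\HH_T f(x)=\sup_{t\in T}|\e^{t\Delta}f(x)|.$$
By Stein's maximal theorem \cite[Chapter III]{S70}, $\HH_T$ is bounded on $L^p$ for $1<p\le+\infty$, whatever $M$ and $T$ may be. Our subject is the endpoint inequality
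\begin{align}\label{W11}
\mu(\{x;\ \HH_Tf(x)>\lambda\})\le C\,\frac{\|f\|_1}{\lambda},\qquad\forall\,\lambda>0,\ f\in L^1(M).
\end{align}
The least admissible $C\in[0,+\infty]$ is denoted by $W(M,T)$.

\subsection{The splitting number of a set of times}\label{SS11}

A \emph{$0$-Cantor set} is a subset of $\R$ with one element. An \emph{$(N+1)$-Cantor set} is a union $F_0\cup F_1$ of two $N$-Cantor sets, called its halves, such that
$$\max F_0<\min F_1,\qquad \min F_1-\max F_0\ge\max\{\diam F_0,\diam F_1\}.$$
The \emph{splitting number} of a non-empty set $T\subseteq\R$ is
$$\s(T)=\sup\{N;\ T\text{ contains an $N$-Cantor set}\}\in\{0,1,\dots,+\infty\},$$
and we put $\s(\emptyset)=0$. This is a translation and dilation invariant variant of the number used by Bateman \cite{B09} for directional maximal operators in the plane. It plays the role of the order of lacunarity of Sj\"ogren and Sj\"olin \cite{SS81}, as Lemmas \ref{pivot} and \ref{converse} will show. Here are some examples.
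\begin{enumerate}[(a)]
\item We always have $\s(T)\le\log_2\#T$. Ternary expansions give $\s(\{1,\dots,3^N\})\ge N$.
\item The set $\{2^{k_1}+\dots+2^{k_m};\ k_1>\dots>k_m,\ k_i\in\Z\}$ has splitting number at most $3m$. This follows from Lemma \ref{converse} by induction on $m$.
\item If $t_k\uparrow+\infty$ and $t_{k+1}/t_k\to1$, then $\s(\{t_k\})=+\infty$, because suitable dilates of this set are arbitrarily dense in $[1,2]$. This applies to $k^2$ and to $\e^{\sqrt k}$.
\end{enumerate}

\subsection{Known results on endpoint estimates}

For $T=(0,+\infty)$, inequality \eqref{W11} is classical under volume doubling and Gaussian upper bounds. Without doubling it has been obtained case by case from precise heat kernel estimates. Examples are non-compact symmetric spaces \cite{A92}, harmonic $AN$ groups \cite{ADY96}, certain manifolds with ends \cite{DLS13} and the Laplacian with drift \cite{LSW16}. Li and Zhu \cite{LZ23} proved the weak type $(1,1)$ of both the Riesz transform and the heat maximal operator on $\H^n\times M$, for doubling manifolds $M$ with suitable heat kernel bounds. One of their aims was to make such results less dependent on sharp kernel estimates.

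For the Riesz transform, all assumptions have since been removed. Chen, Jiang, Li and Li \cite{CJLL26} proved that it is of weak type $(1,1)$ on every complete manifold, which settles the Coulhon--Duong conjecture \cite{CD03} for $1<p<2$. The Poisson $g$-function has the same property \cite{LLL26}. So does the Poisson maximal operator, by the Hopf--Dunford--Schwartz theorem. For the heat maximal operator on $\R^n$, the dependence of the constant on $n$ is studied in \cite{SS26,WYZZZ26}.

The corresponding results of ergodic theory are negative. If $P$ is a self-adjoint Markov operator, then $P^{2n}f$ converges almost everywhere for $f\in L^p$, $p>1$ \cite{S61,R62}. Ornstein \cite{O68} showed that this fails for $p=1$. The even spherical averages of a free group action also converge almost everywhere for $p>1$ \cite{NS94}, and even for $f\in L\log L$ \cite{Bu02}. Tao \cite{T15} showed that they may diverge for $f\in L^1$.

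\subsection{Main results}

In view of \cite{CJLL26}, one would like to know how much of \eqref{W11} holds without any geometric assumption. Our first theorem answers this completely.

\begin{theo}\label{t1}
Let $T\subseteq(0,+\infty)$ be non-empty.
\begin{enumerate}[\rm(i)]
\item On every complete weighted Riemannian manifold $M$, we have $W(M,T)\lesssim1+\s(T)$.
\item For every $n\ge2$ there is a connected complete non-compact Riemannian manifold $M$ of dimension $n$, with its Riemannian measure, such that $W(M,T)\ge\s(T)/100$.
\end{enumerate}
Hence $\HH_T$ is of weak type $(1,1)$ on every complete Riemannian manifold if and only if $\s(T)<+\infty$.
\end{theo}

For instance, $\sup_{k\in\Z}|\e^{2^k\Delta}f|$ satisfies \eqref{W11} with a universal constant, and for any $m\ge2$ times the constant is $O(\log m)$. In the other direction, \eqref{W11} fails on some complete surface already for the times $\e^{\sqrt k}$.

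If the bottom of the spectrum is positive, it is enough to control the local structure of $T$.

\begin{theo}\label{t2}
If $\lambda_1(M)\ge1/\tau$ for some $\tau>0$, then
$$W(M,T)\lesssim1+\sup_{a\ge0}\s\big(T\cap[a,a+\tau]\big).$$
In particular this holds on $\H^n\times M'$ for every complete $M'$ and $n\ge2$, with $\tau=4/(n-1)^2$. If $T$ is bounded, then $\HH_T$ is of weak type $(1,1)$ on $\H^n\times M'$ for every complete $M'$ if and only if $\s(T)<+\infty$.
\end{theo}

The method also shows exactly where the counterexamples of Ornstein and Tao begin. For a measure preserving action of the free group $\F_r$, let $\sigma_nf(x)$ be the average of $f(\gamma x)$ over the elements $\gamma$ of word length $n$. A Markov operator is a positive operator which preserves constants and integrals.

\begin{theo}\label{t3}
Let $r\ge2$ and let $n_1<n_2<\cdots$ be positive integers. The following are equivalent.
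\begin{enumerate}[\rm(a)]
\item $\s(\{n_k\})<+\infty$.
\item For every self-adjoint Markov operator $P$ on a probability space and every $f\in L^1$, the sequence $P^{2n_k}f$ converges almost everywhere.
\item For every probability measure preserving action of $\F_r$ and every $f\in L^1$, the sequence $\sigma_{2n_k}f$ converges almost everywhere.
\end{enumerate}
\end{theo}

\begin{remark}
The manifolds in Theorem \ref{t1}(ii) contain very thin necks, and we do not determine the good sets of times within narrower classes, such as manifolds of bounded geometry. The necessity of the condition in Theorem \ref{t2} is proved only for bounded $T$.
\end{remark}

The upper bounds are proved in Section \ref{S3} and use no information about the heat kernel. They rest on an $L^2$ estimate in which each order of lacunarity costs an additive constant. We pass from there to \eqref{W11} by a truncation modelled on Frostman's energy method in potential theory.

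The lower bound is proved in Section \ref{S4}. The idea of delaying mass by storing it in a set of tiny measure comes from \cite{O68,T15}. What we add is a hierarchical chain fitted to an arbitrary prescribed Cantor set of times. Section \ref{S5} contains the proof of Theorem \ref{t3}, and the appendix carries finite chains over to manifolds.

\section{Preliminaries}

\subsection{Some basic facts about the splitting number}

The first lemma is what makes induction on $\s(T)$ possible. Throughout, $\beta=3/2$.

\begin{lem}\label{pivot}
Let $T\subseteq\R$ be finite, with $\s(T)=N\ge1$. There is $c\in T$ such that each of the sets $T\cap\big(c\pm[\beta^j,\beta^{j+1})\big)$, $j\in\Z$, has splitting number at most $N-1$.
\end{lem}

\begin{proof}
Choose an $N$-Cantor set $F\subseteq T$ of least diameter, and any $c\in F$. Suppose that $T\cap\big(c+[\beta^j,\beta^{j+1})\big)$ contains an $N$-Cantor set $F'$. Then $\diam F\le\diam F'<\beta^j/2$, while
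$$\min F'-\max F\ge\beta^j-\diam F>\beta^j/2.$$
So $F\cup F'$ is an $(N+1)$-Cantor set, which is impossible. The sets to the left of $c$ are treated in the same way.
\end{proof}

The following converse is only needed to compute examples.

\begin{lem}\label{converse}
Let $T\subseteq\R$ and $c\in\R$. If all the sets $T\cap\big(c\pm[2^j,2^{j+1})\big)$, $j\in\Z$, have splitting number at most $N$, then $\s(T)\le N+3$.
\end{lem}

\begin{proof}
Suppose that $T$ contains an $(N+4)$-Cantor set. One of its halves lies strictly on one side of $c$, say on the right. The right half $F$ of that half is contained in $c+[\rho,2\rho]$, where $\rho=\min F-c$. So $F$ meets at most two of the intervals $c+[2^j,2^{j+1})$, and one of them contains a half of $F$. This half is an $(N+1)$-Cantor set, a contradiction.
\end{proof}

We shall label an $N$-Cantor set as $F=\{t_x;\ x\in\Omega\}$, where $\Omega=\{0,1\}^N$ and $t_x$ increases in the lexicographic order. For a binary word $a$, let $\Omega_a$ be the set of $x\in\Omega$ which begin with $a$, and let $D_a=\diam\{t_x;\ x\in\Omega_a\}$. If $a$ has length less than $N$, the definition gives
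\begin{align}\label{cantor}
D_{a0},\,D_{a1}\le\frac{D_a}2,\qquad\frac{D_a}3\le t_x-t_y\le D_a\quad\forall\,y\in\Omega_{a0},\ x\in\Omega_{a1}.
\end{align}
Let $\Omega^+$ be the set of $x\in\Omega$ with at least $N/2$ digits equal to $1$. It contains at least half of the points of $\Omega$.

\subsection{Admissible semigroups}\label{SS22}

Let $(X,\mu)$ be a $\sigma$-finite measure space. Let $(P_t)$ be a semigroup of positive operators on $L^2(\mu)$, indexed by $[0,+\infty)$ or by $\{0,1,2,\dots\}$, with $P_0=I$. Assume that each $P_t$ is a contraction for the $L^1$ and $L^\infty$ norms. We call the semigroup \emph{admissible} if there are $A,B\ge1$ such that
\begin{gather}
\|P_{t+h}-P_t\|_{2\to2}\le A\,\frac ht,\qquad\forall\,t,h>0,\label{An}\\
\Big\|\max_{t\in S}|P_tf|\Big\|_2\le B\|f\|_2,\qquad\Big\|\max_{t\in S}|P_t^*f|\Big\|_2\le B\|f\|_2\label{Max}
\end{gather}
for all finite sets $S$ of times and all $f\in L^2$. The adjoint semigroup is then admissible too. By duality, \eqref{Max} gives
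\begin{align}\label{dual}
\Big\|\sum_iP_{t_i}g_i\Big\|_2\le B\Big\|\sum_ig_i\Big\|_2,\qquad\Big\|\sum_iP^*_{t_i}g_i\Big\|_2\le B\Big\|\sum_ig_i\Big\|_2
\end{align}
for all finite families of times $t_i\ge0$ and of functions $g_i\ge0$.

We need two examples. The heat semigroup of any weighted manifold is admissible with absolute constants, by the spectral theorem and Stein's maximal theorem. Next, let $P$ be a Markov operator such that
\begin{align}\label{ritt}
\sup_{n\ge1}\,n\,\|P^{n+1}-P^n\|_{2\to2}<+\infty.
\end{align}
Then \eqref{An} holds for $(P^n)$ by telescoping. Le Merdy and Xu \cite{LX12} proved that every positive contraction of $L^2$ with property \eqref{ritt} satisfies $\|\sup_n|P^nf|\|_2\le C\|f\|_2$. Applying this to $P$ and $P^*$, we see that $(P^n)$ is admissible.

\section{Proof of Theorem \ref{t1}: the upper bound}\label{S3}

In this section $(P_t)$ is an admissible semigroup. In discrete time, all sets $T$ consist of integers.

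\subsection{An $L^2$ estimate}

For a finite set $T\subseteq\R$, let $K(T)$ be the least constant such that
\begin{align}\label{K}
\sum_{s,t\in T,\ s<t}\<P_{t-s}g_s,g_t\>\le K(T)\Big\|\sum_{t\in T}g_t\Big\|_2^2
\end{align}
for all non-negative functions $g_t\in L^2$. For $S\subseteq T$ we write $G_S=\sum_{t\in S}g_t$. Since the $g_t$ are non-negative,
\begin{align}\label{super}
\sum_i\|G_{S_i}\|_2^2\le\|G_S\|_2^2\quad\text{whenever the $S_i$ are disjoint subsets of }S.
\end{align}

\begin{propo}\label{energy}
We have $K(T)\le(2+9A)B^2\,\s(T)$.
\end{propo}

\begin{proof}
We argue by induction on $N=\s(T)$. If $N=0$, then $T$ has at most one point and the sum in \eqref{K} is empty. Let $N\ge1$ and take $c$ from Lemma \ref{pivot}. By the induction hypothesis and \eqref{super}, the pairs $s<t$ which lie in the same set $c\pm[\beta^j,\beta^{j+1})$ contribute at most $(2+9A)B^2(N-1)\|G_T\|_2^2$. We must show that the other pairs contribute at most $(2+9A)B^2\|G_T\|_2^2$.

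The pairs with $s\le c\le t$ contribute at most
\begin{align}\label{across}
\Big\<\sum_{s\le c}P_{c-s}g_s,\ \sum_{t\ge c}P^*_{t-c}g_t\Big\>\le B^2\|G_T\|_2^2,
\end{align}
by \eqref{dual}.

Next we consider the pairs in $T^+=T\cap(c,+\infty)$. For each $j$ such that the set $T_j=T\cap\big(c+[\beta^j,\beta^{j+1})\big)$ is non-empty, put
\begin{align}\label{blocks}
a_j=\min T_j,\quad b_j=\max T_j,\quad\varphi_j=\sum_{s\in T_j}P_{b_j-s}g_s,\quad\psi_j=\sum_{t\in T_j}P^*_{t-a_j}g_t.
\end{align}
By \eqref{dual}, both $\|\varphi_j\|_2$ and $\|\psi_j\|_2$ are at most $B\|G_{T_j}\|_2$. The pairs which lie in two different sets $T_j$ contribute exactly
$$\sum_{k<j}\<P_{a_j-b_k}\varphi_k,\psi_j\>=\sum_{k<j}\<P_{a_j-c}\varphi_k,\psi_j\>+\sum_{k<j}\<(P_{a_j-b_k}-P_{a_j-c})\varphi_k,\psi_j\>=:I_1+I_2.$$
By positivity, we may drop the restriction $k<j$ in $I_1$. Then \eqref{dual} gives
$$I_1\le\Big\<\sum_k\varphi_k,\ \sum_{t\in T^+}P^*_{t-c}g_t\Big\>\le B^2\|G_{T^+}\|_2^2.$$
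To estimate $I_2$, note that $b_k-c<\beta^{k+1}$, and that $a_j-b_k>\beta^j/3$ if $j\ge k+2$. In this case \eqref{An} implies
$$\|P_{a_j-b_k}-P_{a_j-c}\|_{2\to2}\le3A\,\beta^{k+1-j}.$$
For $j=k+1$ the same bound holds because the left side is at most $2$. Since $\sum_{m\ge1}\beta^{1-m}=3$, Young's inequality and \eqref{super} give
$$|I_2|\le9AB^2\sum_j\|G_{T_j}\|_2^2\le9AB^2\|G_{T^+}\|_2^2.$$

The pairs in $T^-=T\cap(-\infty,c)$ obey the same bounds with $G_{T^-}$ in place of $G_{T^+}$. Indeed, the sum in \eqref{K} is unchanged when $T$ is reflected and $P_t$ is replaced by $P_t^*$. Adding these estimates to \eqref{across} and using \eqref{super} once more completes the induction.
\end{proof}

\subsection{From the $L^2$ estimate to weak type $(1,1)$}

\begin{propo}\label{weak}
Let $T\subseteq[0,+\infty)$ be finite and non-empty. For all $f\in L^1$ and $\lambda>0$,
$$\mu\Big(\Big\{\max_{t\in T}|P_tf|>\lambda\Big\}\Big)\le4\big(1+K(T)\big)\frac{\|f\|_1}\lambda.$$
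\end{propo}

\begin{proof}
By positivity and monotone convergence we may assume that $0\le f\in L^1\cap L^2$. Write $K=1+K(T)$. The set $E=\{\max_{t\in T}P_tf>\lambda\}$ has finite measure. Divide it into disjoint measurable sets $E_t$, $t\in T$, with $P_tf>\lambda$ on $E_t$, and put
$$h_s=\sum_{t\in T,\ t\ge s}P^*_{t-s}\chi_{E_t},\qquad s\in T.$$
Taking $g_t=\chi_{E_t}$ in \eqref{K}, we get $\sum_s\int_{E_s}h_s\,\d\mu\le K\mu(E)$. So the sets $E'_s=E_s\cap\{h_s\le2K\}$ satisfy
\begin{align}\label{half}
\sum_{s\in T}\mu(E'_s)\ge\frac12\,\mu(E).
\end{align}

Define $h'_s$ in the same way as $h_s$, but with $E'_t$ in place of $E_t$. We claim that $h'_s\le2K$ almost everywhere on $X$, for every $s\in T$. This is clear for $s=\max T$. Suppose that it holds for the successor $s^+$ of $s$ in $T$. On $E'_s$ we have $h'_s\le h_s\le2K$. Outside $E'_s$ we have $h'_s=P^*_{s^+-s}h'_{s^+}\le2K$. The claim follows by downward induction.

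With $s_0=\min T$, we conclude from \eqref{half} that
$$\frac\lambda2\,\mu(E)\le\sum_{t\in T}\<P_tf,\chi_{E'_t}\>=\<P_{s_0}f,h'_{s_0}\>\le2K\|f\|_1.\qedhere$$
\end{proof}

Exhausting $T$ by finite sets, we obtain the following general statement.

\begin{theo}\label{general}
For every admissible semigroup and every countable set $T$ of times,
$$\Big\|\sup_{t\in T}|P_tf|\Big\|_{L^{1,\infty}}\le4\big(1+(2+9A)B^2\s(T)\big)\|f\|_1.$$
\end{theo}

On a manifold, $\e^{t\Delta}f(x)$ is continuous in $t>0$, so $T$ may be replaced by a countable dense subset. Theorem \ref{t1}(i) is proved.

\subsection{Manifolds with a positive bottom of the spectrum}\label{SS33}

We now prove the estimate of Theorem \ref{t2}. We may assume that $T$ is finite. Let $N=\sup_a\s(T\cap[a,a+\tau])$, and use the notation \eqref{blocks} for the sets $T_j=T\cap[j\tau,(j+1)\tau)$. By Proposition \ref{energy} and \eqref{super}, the pairs within a single $T_j$ contribute $O(N)\|G_T\|_2^2$ to \eqref{K}. Since $\|\e^{t\Delta}\|_{2\to2}\le\e^{-t/\tau}$, the other pairs contribute
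$$\sum_{k<j}\<\e^{(a_j-b_k)\Delta}\varphi_k,\psi_j\>\le B^2\sum_{k<j}\e^{k+1-j}\|G_{T_k}\|_2\|G_{T_j}\|_2\lesssim\|G_T\|_2^2.$$
Hence $K(T)\lesssim1+N$, and Proposition \ref{weak} applies. For the direct product, recall that $\lambda_1(\H^n\times M')\ge\lambda_1(\H^n)=(n-1)^2/4$.

\section{Proof of Theorem \ref{t1}: the lower bound}\label{S4}

Fix $N\ge1$ and an $N$-Cantor set $F=\{t_x;\ x\in\Omega\}\subseteq(0,+\infty)$.

\subsection{A Markov chain fitted to a Cantor set}

Consider the continuous time chain on $\Omega$ with generator
$$L_0g(x)=\sum_{a}\frac1{D_a}\bigg(\frac1{\#\Omega_a}\sum_{z\in\Omega_a}g(z)-g(x)\bigg),$$
where $a$ runs over the prefixes of $x$ of length $0,1,\dots,N-1$. In other words, each word $a$ carries a Poisson clock of rate $1/D_a$. When it rings, a particle in $\Omega_a$ moves to a uniformly chosen point of $\Omega_a$. The transition probabilities $\kappa_t(y,x)$ of this chain are symmetric.

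Suppose that a unit mass is placed at $y$ at time $t_y$, for every $y\in\Omega$. The final mean density is $1$. The next lemma shows that half of the points $x$ nevertheless see a density of order $N$ at their own time $t_x$.

\begin{lem}\label{cascade}
For every $x\in\Omega^+$ we have $\sum_{y<x}\kappa_{t_x-t_y}(y,x)>N/40$.
\end{lem}

\begin{proof}
Let $y\in\Omega_{a0}$, $x\in\Omega_{a1}$ and $t=t_x-t_y$. By \eqref{cantor}, $D_a/3\le t\le D_a$, and the clocks of the proper prefixes of $a$ have total rate at most $1/D_a$. Consider the event that none of these clocks rings in $[0,t]$ while the clock of $a$ does. Its probability is at least $\e^{-1}(1-\e^{-1/3})>1/10$.

Given this event, the particle started at $y$ is uniformly distributed on $\Omega_a$ at time $t$, because the moves attached to longer words preserve that distribution. Therefore
$$\kappa_t(y,x)>\frac1{10\,\#\Omega_a}.$$
Summing over $y\in\Omega_{a0}$ gives more than $1/20$. Each digit $1$ of $x$ provides one such word $a$, and the corresponding sets $\Omega_{a0}$ are disjoint.
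\end{proof}

We now produce the delayed masses from a single initial datum.

\begin{lem}\label{chain}
There are a finite set $V\supseteq\Omega$, a positive weight $\pi$ on $V$ equal to $1$ on $\Omega$, the generator $L$ of an irreducible chain reversible with respect to $\pi$, and a function $f\ge0$ on $V$, such that
$$\sum_{v\in V}f(v)\pi(v)=2^N,\qquad\e^{t_xL}f(x)>\frac N{40}\quad\forall\,x\in\Omega^+.$$
\end{lem}

\begin{proof}
Let $R\ge1$ be an integer and let $\varepsilon>0$. Keep the rates of $L_0$ on $\Omega$, and attach to each $y\in\Omega$ a path
$$(y,0),\ (y,1),\ \dots,\ (y,R)=y.$$
Along this path the chain jumps forward at rate $R/t_y$ and backward at rate $\varepsilon R/t_y$. The resulting chain $(Z_t)$ is reversible for the weight $\pi(y,j)=\varepsilon^{R-j}$. Let $f=1/\pi$ at the points $(y,0)$ and $f=0$ elsewhere. By reversibility,
$$\e^{tL}f(x)=\sum_{y\in\Omega}\PP_{(y,0)}(Z_t=x),\qquad x\in\Omega.$$
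As $\varepsilon\to0$, the term indexed by $y$ tends to $\mathbb E[\kappa_{t-\theta_y}(y,x);\ \theta_y\le t]$, where $\theta_y$ is a sum of $R$ independent exponential variables of mean $t_y/R$. As $R\to+\infty$, $\theta_y$ tends to $t_y$ in probability. So for $t=t_x$ and $y<x$ the iterated limit is $\kappa_{t_x-t_y}(y,x)$. By Lemma \ref{cascade}, it suffices to choose $R$ large and then $\varepsilon$ small.
\end{proof}

\subsection{Construction of the manifold}

Finite reversible chains are limits of manifolds with thin necks. This is a familiar device in spectral geometry (see \cite{CdV87}). The following form is proved in the appendix.

\begin{lem}\label{necks}
Let $n\ge2$, and let $L$ generate an irreducible chain on a finite set $V$, reversible with respect to $\pi$. For small $\delta>0$ there are closed connected Riemannian $n$-manifolds $M_\delta$, disjoint sets $Y_v\subseteq M_\delta$ for $v\in V$, and linear maps $J:\R^V\to C(M_\delta)$, with the following properties.
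\begin{enumerate}[\rm(a)]
\item $Jg=g(v)$ on $Y_v$, and $\min g\le Jg\le\max g$ on $M_\delta$.
\item As $\delta\to0$, $\mu(Y_v)\to\pi(v)$ and $\mu(M_\delta\setminus\bigcup_vY_v)\to0$.
\item As $\delta\to0$, $\|\e^{t\Delta/\delta}Jg-J\e^{tL}g\|_2\to0$ for every $g$ and every $t>0$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Theorem \ref{t1}(ii)]
Let $F\subseteq T$ be an $N$-Cantor set with $N\ge1$, and apply Lemma \ref{necks} to the chain of Lemma \ref{chain}. As $\delta\to0$, we have $\|Jf\|_1\to2^N$, while the set where $\max_{t\in F}\e^{t\Delta/\delta}Jf>N/40$ has measure at least $2^{N-1}-o(1)$. Multiplying the metric by $\delta$ replaces $\Delta$ by $\Delta/\delta$, and multiplies the measure by a constant, which does not affect \eqref{W11}. So there are a closed $n$-manifold $M_N$ and a bounded function $f_N\ge0$ on it such that
\begin{align}\label{bad}
\frac N{40}\,\mu\Big(\Big\{\max_{t\in F}\e^{t\Delta}f_N>\frac N{40}\Big\}\Big)>\frac N{100}\,\|f_N\|_1.
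\end{align}

Remove a small closed ball from $M_N$ and call the rest $U_N$. As the ball shrinks to a point, the Dirichlet heat kernel of $U_N$ increases to the heat kernel of $M_N$, because a point has zero capacity when $n\ge2$. Hence, for a small enough ball, \eqref{bad} holds for the Dirichlet semigroup of $U_N$. By domain monotonicity, $W(M,T)>N/100$ on every manifold $M$ which contains an isometric copy of $U_N$.

Finally, start from $\R^n$. For each positive integer $N\le\s(T)$, form a connected sum with $M_N$ inside the unit ball centred at $(3N,0,\dots,0)$. Choose a smooth metric which is the given one on each $U_N$ and is Euclidean outside these balls. Every divergent curve crosses infinitely many of the untouched shells $\{3k+1<|z|<3k+2\}$, so the resulting manifold $M$ is complete. It satisfies $W(M,T)\ge\s(T)/100$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t2}]
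Let $T$ be bounded with $\s(T)=+\infty$, and let $M'$ be given by Theorem \ref{t1}(ii). Let $\chi$ be the indicator function of a ball in $\H^n$. On a smaller concentric ball, $\e^{t\Delta_{\H^n}}\chi$ is bounded below by a positive constant for $0<t\le\sup T$. Testing \eqref{W11} on $\chi\otimes f$ with $f\ge0$ gives $W(\H^n\times M',T)=+\infty$. The rest was proved in Section \ref{SS33}.
\end{proof}

\section{Generalizations to pointwise ergodic theorems}\label{S5}

In this section we prove Theorem \ref{t3}. Put $T=\{n_k\}$. In both (b) and (c), almost everywhere convergence is known for $f\in L^2$ \cite{S61,NS94}. By the Banach principle, each of them follows from a weak type $(1,1)$ inequality along $T$.

For the converse implications, suppose that $\s(T)=+\infty$. The right half of an $(N+1)$-Cantor set of positive integers lies beyond $2^N$, so every tail of $T$ has infinite splitting number. Write $\mathcal A_n$ for $P^{2n}$ or for $\sigma_{2n}$. It is enough to establish the following property.

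\medskip
\noindent$(*)$ \emph{For every $N\ge2$ there are a system on a finite probability space and a function $f\ge0$ of mean at most $1$, such that $\sup_{n\in T,\,n\ge N}\mathcal A_nf>N/40$ with probability at least $1/4$.}
\medskip

Indeed, let $(X_m,f_m)$ be given by $(*)$ for $N=m^3$, $m\ge2$. Equip $\prod_mX_m$ with the tensor product of the operators, or with the diagonal action. The function $f(x)=\sum_mm^{-2}f_m(x_m)$ is integrable. The events in $(*)$ are independent, so almost surely infinitely many of them occur, and $\limsup_k\mathcal A_{n_k}f=+\infty$ almost everywhere. The lower limit is finite almost everywhere, by Fatou's lemma.

\subsection{Powers of self-adjoint Markov operators}

If $P$ is self-adjoint, then $P^2$ satisfies \eqref{ritt} by the spectral theorem. So (a) implies (b), by Theorem \ref{general}.

To prove $(*)$, take an $N$-Cantor set $\{t_x\}\subseteq T\cap[N,+\infty)$ and $0<\varepsilon<1$. Attach to each $y\in\Omega$ a path $(y,0),\dots,(y,2t_y)=y$, with weights $\pi(y,j)=\varepsilon^{2t_y-j}$. Let $P$ move forward along the paths with probability $1-\varepsilon$, and backward with probability $\varepsilon(1-\varepsilon)$. From $y\in\Omega$, let it move to $x\in\Omega$ with probability $(1-\varepsilon)\kappa_{1/2}(y,x)$. With the remaining probability it stays put.

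This chain is reversible with respect to $\pi$. Let $f=1/\pi$ at the points $(y,0)$ and $f=0$ elsewhere. By Lemma \ref{cascade},
$$\liminf_{\varepsilon\to0}P^{2t_x}f(x)\ge\sum_{y<x}\kappa_{t_x-t_y}(y,x)>\frac N{40},\qquad x\in\Omega^+.$$
We have $\sum f\pi=2^N$, and the total weight decreases to $2^N$ as $\varepsilon\to0$. After normalizing $\pi$, we obtain $(*)$ for small $\varepsilon$. Hence (b) implies (a).

\subsection{Spherical averages on free groups: convergence}

Put $q=2r-1\ge3$. Recall that
\begin{align}\label{sph}
q\,\sigma_{n+2}=(q+1)\,\sigma_1\sigma_{n+1}-\sigma_n,\qquad n\ge0.
\end{align}

\begin{lem}\label{rec}
Let $S$ be a self-adjoint contraction of a Hilbert space. Suppose that $qv_{n+2}=(q+1)Sv_{n+1}-v_n$ for all $n\ge0$. Then
$$\|v_n\|+(n+1)\|v_{n+2}-v_n\|+(n+1)\|(I-|S|)v_n\|\lesssim_q\|v_0\|+\|v_1\|.$$
\end{lem}

\begin{proof}
We have $v_n=p_n(S)v_0+\tilde p_n(S)v_1$ for certain polynomials. By the spectral theorem, we may therefore assume that $S=s\in[-1,1]$ and that $v_0,v_1$ are scalars of modulus at most $1$. Let $z_1,z_2$ be the roots of $qz^2-(q+1)sz+1$, with $|z_2|\le|z_1|$. Their product is $1/q$.

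If $|z_1|\le q^{-1/4}$, then $|v_n|\lesssim_q(n+1)q^{-n/4}$, which is enough. Otherwise the roots are real and $|z_2|<q^{-3/4}$, so $v_n=c_1z_1^n+c_2z_2^n$ with $|c_1|+|c_2|\lesssim_q1$. The identity
$$(q+1)(1-|s|)=(1-|z_1|)(q-|z_1|^{-1})$$
shows that $|z_1|\le1$ and $1-|s|\le1-|z_1|$. We conclude by using $(n+1)(1-|z_1|)|z_1|^n\le1$.
\end{proof}

Following Bufetov \cite{Bu02}, we express $\sigma_n$ through the powers of one Markov operator. Let $\Sigma$ be the set of generators and their inverses, with the uniform probability. On $L^2(X\times\Sigma)$, let $\Pi$ be the averaging in the second variable, and put
$$Ug(x,\gamma)=g(\gamma x,\gamma^{-1}),\qquad Qg(x,\gamma)=\frac1q\sum_{\gamma'\ne\gamma^{-1}}g(\gamma x,\gamma').$$
Then $U$ is a unitary involution, $Q$ is a Markov operator, and $\sigma_nf=\Pi Q^nf$ for functions $f$ of $x$ alone. Moreover
$$qQ=U\big((q+1)\Pi-I\big),\qquad Q^{-1}=\big((q+1)\Pi-qI\big)U.$$
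Hence $qQ+Q^{-1}=(q+1)S$, where
$$S=\tfrac12\big(U(2\Pi-I)+(2\Pi-I)U\big)$$
is a self-adjoint contraction. Lemma \ref{rec}, applied to $v_n=Q^ng$, shows that $Q^2$ satisfies \eqref{ritt}.

If $\s(T)<+\infty$, Theorem \ref{general} now gives the weak type $(1,1)$ of $\sup_{n\in T}|Q^{2n}f|$. Since $|\sigma_{2n}f(x)|\le\max_{\gamma\in\Sigma}|Q^{2n}f(x,\gamma)|$ and $\Sigma$ is finite, (a) implies (c).

\subsection{Spherical averages on free groups: divergence}

It remains to prove $(*)$ for $\F_r$. Fix $N\ge2$ and a large parameter $\Lambda\ge q^2$. In this subsection, implicit constants may depend on $N$ and $q$, but on nothing else.

\medskip
\noindent\emph{The times.} There is an $N$-Cantor set $\{t_x\}\subseteq T\cap[N,+\infty)$ such that
\begin{align}\label{sparse}
D_a\ge\Lambda\max\{1,D_{a0},D_{a1}\}
\end{align}
for all words $a$ of length less than $N$. To find it, choose $m$ with $2^m-1\ge\Lambda$ and start from an $N(m+1)$-Cantor set. Each of its halves has diameter at least $2^m-1$. Each half also contains an $(N-1)(m+1)$-Cantor set whose diameter is at least $2^m$ times smaller. Keep these two subsets and repeat the procedure inside them.

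Let $\ell_a\ge1$ be the integer with $q^{\ell_a}\le\Lambda^{-1/2}D_a<q^{\ell_a+1}$.

\medskip
\noindent\emph{The chain.} For each $y\in\Omega$, take a cycle of $N+1$ \emph{hubs} $(y,0),\dots,(y,N)$, each of weight $1$. To each hub attach an \emph{arm}, that is, a path with vertices $0,1,\dots,\ell$ whose vertex $0$ is the hub. We call the vertex $\ell$ the tip.

From a hub, the chain moves to each of its three neighbours with probability $1/(q+1)$, and otherwise stays put. The vertex $i\ge1$ of an arm has weight $q^{-i}$. From there the chain moves towards the hub with probability $q/(q+1)$, and outwards with probability $1/(q+1)$. The lengths of the arms and the rules at the tips are as follows.
\begin{itemize}
\item For $1\le k\le N$, the arm of $(y,k)$ has length $\ell_a$, where $a=y_1\cdots y_{k-1}$. The outward move from its tip leads to the tip of the arm of $(y',k)$, where $y'$ is obtained from $y$ by changing the $k$-th digit.
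\item The arm of $(y,0)$ has length $\ell=2t_y$. As an exception, its tip has weight $q^{1-\ell}/(q+1)$, and from there the chain moves inwards with probability $1$.
\end{itemize}
Call the weight $\pi$, the transition probabilities $p(i,j)$ and the transition operator $S$. The chain is reversible, and an arm without its hub has weight at most $1/2$.

\medskip
\noindent\emph{The action.} All the numbers $(q+1)p(i,j)$ are integers, and $\pi$ is rational. Replace each state $i$ by a set $X_i$ of even cardinality proportional to $\pi(i)$. By reversibility, there is a $(q+1)$-regular multigraph on $X=\bigcup_iX_i$ in which each vertex of $X_i$ has $(q+1)p(i,j)$ edges leading into $X_j$. For $i=j$ one uses copies of a perfect matching of $X_i$.

By Petersen's theorem, a finite $2r$-regular multigraph is a union of $r$ edge-disjoint $2$-regular spanning subgraphs. Orienting their cycles gives $r$ permutations of $X$, hence an action of $\F_r$ which preserves the uniform measure. On functions which are constant on each $X_i$, the operator $\sigma_1$ acts as $S$. By \eqref{sph}, all computations with such functions can be done in $L^2(\pi)$.

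\medskip
\noindent\emph{Three inequalities.} Write $\E(g)=\<(I-S)g,g\>$. On any arm, telescoping and Young's inequality give, for either choice of sign,
\begin{align}\label{hardy}
\sum_{i=1}^\ell q^{-i}|g(i)-(\pm1)^ig(0)|^2\lesssim\sum_{i=1}^\ell q^{-i}|g(i)\mp g(i-1)|^2.
\end{align}
We have $\<(I+S)g,g\>=\frac12\sum_{i,j}\pi(i)p(i,j)|g(i)+g(j)|^2$, and the chain stays at a hub with probability at least $1/4$. So \eqref{hardy} with the lower sign yields $\<(I+S)g,g\>\gtrsim\|g\|_2^2$. The spectrum of $S$ is thus bounded away from $-1$, and
\begin{align}\label{i1}
\E(g)\lesssim\<(I-|S|)g,g\>.
\end{align}

For a word $a$ of length less than $N$, let $V_a$ consist of the hubs $(y,k)$ with $y\in\Omega_a$, together with their arms. Any two hubs of $V_a$ are joined by a path along which the reciprocals of the conductances $\pi(i)p(i,j)$ have sum $O(q^{\ell_a})$. By the Cauchy--Schwarz inequality, the values of $g$ at these hubs differ by $O\big((q^{\ell_a}\E(g))^{1/2}\big)$. Together with \eqref{hardy} with the upper sign, this gives
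\begin{align}\label{i2}
\|g-g_{V_a}\|^2_{L^2(V_a)}\lesssim\Lambda^{-1/2}D_a\,\E(g),
\end{align}
where $g_{V_a}$ is the mean of $g$ on $V_a$.

The edges which leave $V_a$ have conductance $q^{-\ell_b}/(q+1)$, where $b$ is a proper prefix of $a$. By \eqref{sparse},
\begin{align}\label{i3}
\E(\chi_{V_a})\lesssim\Lambda^{-1/2}D_a^{-1}.
\end{align}

\medskip
\noindent\emph{The lower bound.} Fix $y\in\Omega_{a0}$. For a vertex $i$ of the arm of $(y,0)$, let $e_i=\chi_{\{i\}}/\pi(i)$, and put $f_y=e_{2t_y}$. By reversibility,
$$Se_{2t_y}=e_{2t_y-1},\qquad(q+1)Se_i=qe_{i-1}+e_{i+1}\quad(1\le i<2t_y).$$
So \eqref{sph} gives $\sigma_nf_y=e_{2t_y-n}$ for $0\le n\le2t_y$.

Put $v_n=\sigma_{2t_y-1+n}f_y$. Then $v_0=e_1$ and $v_1=e_0$ have norms $\sqrt q$ and $1$. By Lemma \ref{rec} and \eqref{i1},
\begin{align}\label{decay}
\E(v_n)\lesssim\frac1{n+1}.
\end{align}
The masses $m_n=\<v_n,\chi_{V_a}\>$ satisfy $m_0=m_1=1$ and
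$$q(m_{n+2}-m_{n+1})-(m_{n+1}-m_n)=-(q+1)\<(I-S)v_{n+1},\chi_{V_a}\>.$$
Since $q>1$, the Cauchy--Schwarz inequality for $\E$, together with \eqref{i3} and \eqref{decay}, gives
\begin{align}\label{mass}
|m_n-1|\lesssim\sum_{i\le n}\E(v_i)^{1/2}\E(\chi_{V_a})^{1/2}\lesssim\Lambda^{-1/4}(n/D_a)^{1/2},\qquad n\ge1.
\end{align}

Now let $x\in\Omega_{a1}$. Then $\sigma_{2t_x}f_y=v_n$ with $n=2(t_x-t_y)+1\sim D_a$. By \eqref{i2}, \eqref{decay} and \eqref{mass}, this function equals $1/\pi(V_a)+O(\Lambda^{-1/4})$ at every hub of $V_a$. Since $\pi(V_a)\le2(N+1)\,\#\Omega_a$, for large $\Lambda$ we get
$$\sigma_{2t_x}f_y\ge\frac1{3(N+1)\,\#\Omega_a}\qquad\text{at the hubs }(x,k),\ 0\le k\le N.$$

Let $f=(N+1)\sum_{y\in\Omega}f_y$. The total weight lies between $(N+1)2^N$ and $2(N+1)2^N$. So $f$ has mean at most $1$, and the hubs $(x,k)$ with $x\in\Omega^+$ carry at least a quarter of the total weight. Summing over $y$ and $a$ as in Lemma \ref{cascade}, we find $\sigma_{2t_x}f\ge N/12$ at these hubs. This proves $(*)$, and completes the proof of Theorem \ref{t3}.\qed

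\section{Appendix: proof of Lemma \ref{necks}}

Regard $V$ as a graph, whose edges $e=\{v,w\}$ are the pairs of distinct points with $c_e=\pi(v)L(v,w)>0$. For each $v$, take a flat $n$-torus of volume $\pi(v)$. In it choose disjoint closed Euclidean balls of a small fixed radius $r_0$, one for each edge at $v$. Fix a smooth non-decreasing function $H$ on $\R$ with $H(s)=1$ for $s\le0$ and $H(s)=s$ for $s\ge2$.

Define $\rho_e$ by $|\mathbb S^{n-1}|\,\rho_e^{n-1}=\delta c_e$, with $\delta$ so small that $\rho_e<r_0/4$ for all $e$. Replace the ball attached to $e$ by $[0,r_0]\times\mathbb S^{n-1}$, with the metric
$$\d s^2+\rho_e^2H(s/\rho_e)^2\,\d\theta^2.$$
Let $Y_v$ be the torus modified in this way. For each edge $e=\{v,w\}$, join the corresponding boundary spheres of $Y_v$ and $Y_w$ by a cylinder of length $1$ and radius $\rho_e$. This gives a smooth closed connected manifold $M_\delta$. Let $Jg$ equal $g(v)$ on $Y_v$ and be affine along each cylinder. Properties (a) and (b) are clear.

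To prove (c), put $\DD(\phi,\psi)=\delta^{-1}\int\<\nabla\phi,\nabla\psi\>\,\d\mu$ and $\DD(\phi)=\DD(\phi,\phi)$. Let $\phi\in W^{1,2}(M_\delta)$ be real. Denote by $\phi_{e,v}(s)$ its mean on the sphere with coordinate $s$ in the part of $Y_v$ attached to $e$. Integration along the cylinders gives
\begin{align}\label{a1}
\DD(Jg,\phi)=\sum_{e=\{v,w\}}c_e\big(g(v)-g(w)\big)\big(\phi_{e,v}(0)-\phi_{e,w}(0)\big).
\end{align}
By the Cauchy--Schwarz inequality, for $s,s'\in[0,r_0]$,
$$|\phi_{e,v}(s)-\phi_{e,v}(s')|^2\le\frac{\DD(\phi)}{c_e}\int_0^{r_0}H(u/\rho_e)^{1-n}\,\d u=o(1)\,\DD(\phi).$$
The last step uses $n\ge2$ and dominated convergence. Here and below, $o(1)$ tends to $0$ with $\delta$, uniformly in $\phi$.

Let $\phi_v$ be the mean of $\phi$ on the torus of $v$ with the concentric balls of radius $r_0/2$ removed. This is a connected domain which does not depend on $\delta$. By its Poincar\'e inequality, the mean of $\phi$ on each shell $r_0/2<s<r_0$ is within $O(\delta^{1/2})\DD(\phi)^{1/2}$ of $\phi_v$. It follows that all the numbers $\phi_{e,v}(s)$, and also the mean of $\phi$ on $Y_v$, are within $o(1)\DD(\phi)^{1/2}$ of $\phi_v$. Now combine \eqref{a1} with (b) and with the identity
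$$\sum_{e=\{v,w\}}c_e\big(g(v)-g(w)\big)(\phi_v-\phi_w)=-\sum_v\pi(v)\,Lg(v)\,\phi_v.$$
We obtain
\begin{align}\label{a2}
|\DD(Jg,\phi)+\<JLg,\phi\>|\le o(1)\,\|g\|_\infty\big(\DD(\phi)^{1/2}+\|\phi\|_2\big).
\end{align}

Finally, let $g_t=\e^{tL}g$ and $\phi^t=\e^{t\Delta/\delta}Jg-Jg_t$. Then $\phi^0=0$, and $\|\phi^t\|_2$ is bounded uniformly in $t$ and $\delta$. By \eqref{a2},
$$\frac12\frac{\d}{\d t}\|\phi^t\|_2^2=-\DD(\phi^t)-\DD(Jg_t,\phi^t)-\<JLg_t,\phi^t\>\le o(1),$$
uniformly in $t>0$. Integrating in $t$ proves (c).\qed

\end{document}
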